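\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\done}{$\Box$\medskip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Sharp scattering bounds for the focusing, energy-critical nonlinear Schr\"odinger equation in dimension $d=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We consider the focusing cubic Schr\"odinger equation on $\R^4$, with no symmetry assumption. We show that the largest $L^6_{t,x}$ scattering size of a solution with $\|\nabla u(t)\|_2^2\le\|\nabla W\|_2^2-\delta$ is asymptotic to $\frac{256\pi^5}{5}\delta^{-1}(\log\delta)^{-2}$ as $\delta\to0$. We also prove scattering, with an explicit bound, for solutions of any energy for which the operator $-\Delta-|u(t)|^2$ stays uniformly positive.

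\section{Introduction}

This paper is about the initial value problem
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)=-|u|^2u,\qquad u(0)=u_0\in\dot H^1(\R^4).
\end{equation}
Its energy $E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$ is conserved, and is invariant under the symmetry $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

\begin{definition}[Scattering size]
Set $S_I(u)=\int_I\int|u|^6\,dx\,dt$. A solution on $I$ belongs to $C(I;\dot H^1)$ and has $S_J(u)<\infty$ for compact $J\subset I$. It scatters forward if $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^1$ as $t\to\infty$, and similarly backward.
\end{definition}

\noindent A maximal solution scatters in a given time direction exactly when its scattering size in that direction is finite \cite{CW,KVnotes}. The ground state $W=(1+|x|^2/8)^{-1}$ is a stationary solution, so it does not scatter. It satisfies
\[
\int W^3=32\pi^2,\qquad\int W^4=\int|\nabla W|^2=\frac{32\pi^2}3,\qquad\int W^6=\frac{16\pi^2}5 .
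\]
Up to symmetries and constant multiples, it is the only optimizer of the Sobolev inequality $\|f\|_4\le\|W\|_4^{-1}\|\nabla f\|_2$ \cite{Aubin,Talenti}.

\begin{theorem}[Dodson \cite{D}]\label{tD}
If $E(u_0)<E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$, then the solution of $(\ref{nls})$ is global and scatters in both directions.
\end{theorem}

\noindent The radial case is due to Kenig and Merle \cite{KM}. The nonradial analogue was proved by Killip and Visan \cite{KV} for $d\ge5$, and by Su and Zhao \cite{SZ} for $d=3$. Radial solutions with energy $E(W)$ were classified by Duyckaerts and Merle \cite{DM1}. We will use the following part of the nonradial classification.

\begin{theorem}[Ma, Miao, Murphy and Zheng \cite{MMMZ}]\label{tM}
If $E(u_0)=E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$, then the solution of $(\ref{nls})$ is global and scatters in at least one direction.
\end{theorem}

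\noindent We strengthen theorem \ref{tD} in two ways. First, we remove the restriction on the energy and replace the compactness argument of \cite{D} by an explicit bound. Let
\begin{equation}\label{beta}
\beta(f)=\sup_{\|\nabla\phi\|_2=1}\int|f|^2|\phi|^2\,dx,\quad\text{so that}\quad
\beta(f)\le\frac{\|f\|_4^2}{\|W\|_4^2}\le\frac{\|\nabla f\|_2^2}{\|\nabla W\|_2^2},\quad\beta(W)=1 .
\end{equation}

\begin{theorem}\label{t1}
There is an absolute constant $C$ such that, if $u$ solves $(\ref{nls})$ on $I$ and $\sup_I\beta(u(t))\le1-\delta$ with $0<\delta\le\frac12$, then
\[
S_I(u)\le\exp\Big(\Big(\frac{2+E(u)}\delta\Big)^{C/\delta}\Big).
\]
Thus a maximal solution scatters forward if and only if $\limsup_{t\to\sup I}\beta(u(t))<1$.
\end{theorem}

\noindent By $(\ref{beta})$ and the energy trapping of \cite{KM}, this contains theorem \ref{tD}. Qualitative scattering under a bound on the potential energy was proved in \cite{DR}, for radial data or $d\ge5$.

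Second, we find the exact rate at which the bound degenerates at the threshold. The arguments of \cite{KV,D} work under the assumption $\sup_I\|\nabla u(t)\|_2<\|\nabla W\|_2$, which is weaker than that of theorem \ref{tD}. They show that
\[
\mathcal S(\delta)=\sup\Big\{S_I(u):\ u\text{ solves }(\ref{nls})\text{ on an interval }I,\ \ \sup_I\|\nabla u(t)\|_2^2\le\|\nabla W\|_2^2-\delta\Big\}
\]
is finite for each $\delta>0$, with no information on its size.

\begin{theorem}\label{t2}
As $\delta\to0^+$,
\[
\mathcal S(\delta)=\Big(\frac{256\pi^5}5+o(1)\Big)\frac1{\delta\,(\log\delta)^2}.
\]
\end{theorem}

\noindent The closest earlier result concerns solutions with $E(u)\le E(W)-\delta$. Their maximal scattering size grows like $|\log\delta|$; see \cite{DM2} for radial data and \cite{MMMZ} in general. That rate is set by the unstable eigenvalue of $W$. The mechanism in theorem \ref{t2} is different. The nearly extremal solutions that we construct have energy close to $E(W)+\delta/2$. They consist of a ground state and a long wave, which turns the phase of the ground state and thereby lowers the kinetic energy. The logarithm reflects the logarithmic divergence of $\int W^2$.\medskip

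\noindent\textbf{Remark:} The examples for the lower bound obey the kinetic energy constraint on a bounded interval, as the definition of $\mathcal S$ allows. We do not claim that the bound in theorem \ref{t1} is optimal. Whether it can be made polynomial in $E(u)$ and $1/\delta$ is left open.\medskip

\noindent\textbf{Outline of Proof:} Section 2 contains three linear lemmas. In \S3 we prove an interaction Morawetz estimate with a nearly quadratic, singular weight. In \S4 we combine it with a long time Strichartz estimate to prove theorem \ref{t1}. In \S5 we show that a solution with large scattering size and kinetic energy at most that of $W$ stays near a ground state. In \S6 we derive the law of motion of that ground state. Theorem \ref{t2} is proved in \S7 and \S8. Theorem \ref{tM} is used only in \S5.

\section{Linear estimates and harmonic analysis}

The letter $N$ denotes a dyadic number. The multiplier of $P_{\le N}$ equals one on $|\xi|\le N$ and vanishes on $|\xi|\ge2N$. We write $P_N=P_{\le N}-P_{\le N/2}$ and $u_N=P_Nu$. Mixed norms $L^pL^q$ are taken in time, then space. We use Bernstein's inequality, the Littlewood--Paley theorem, the dispersive estimate, and the endpoint Strichartz estimate \cite{KT} in the form
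\begin{equation}\label{str}
\Big(\sum_N\|f_N\|^2_{L^\infty L^2\cap L^2L^4}\Big)^{1/2}\lesssim\|f(t_0)\|_2+\|(i\partial_t+\Delta)f\|_{L^2L^{4/3}}.
\end{equation}
For the local theory of $(\ref{nls})$, including stability and persistence of regularity, see \cite{KVnotes}.

Fix a Schwartz function $k\ge0$ with $k\ge1$ on $|x|\le4$ and $\hat k$ supported in $|\xi|\le\frac1{10}$. The first lemma is a version of the localized double Duhamel argument of \cite{CKSTT,KV3,D}.

\begin{lemma}\label{lDD}
Suppose $(i\partial_t+\Delta)f=G+H$ on $J=[t_-,t_+]$, where $\hat H$ is supported in $|\xi|\le2N$ and $N\ge2$. Then
\[
\int_J\|k*|f|^2\|_2\,dt\lesssim\|f(t_-)\|_2^2+\|f(t_+)\|_2^2+\|G\|_{L^2L^{4/3}}^2+(\log N)\|H\|_{L^2L^1}^2 .
\]
\end{lemma}

\pf Extend $H$ by zero. Duhamel's formula from $t_\pm$ gives $f=a_\pm+b_\pm$, where $b_\pm(t)$ is the contribution of $H(s)$ with $0<\pm(s-t)\le N^2$.

The contribution of $\tau<\pm(s-t)\le2\tau$ is $O(\tau^{-1}\|H\|_{L^2L^1})$ in $L^2L^\infty$ by the dispersive estimate. It is $O(\tau^{1/2}N\|H\|_{L^2L^1})$ in $L^2L^2$ by the Strichartz and Bernstein inequalities. Hence it is $O(N^{1/2}\tau^{-1/4}\|H\|_{L^2L^1})$ in $L^2L^4$. Summing over dyadic $\tau\ge N^2$ and using $(\ref{str})$, we see that $\|a_\pm\|^2_{L^2L^4}$ obeys the required bound.

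Pointwise, $|f|^2\le|a_-|^2+|a_+|^2+2\re(b_-\bar b_+)$. The operator $e^{it\Delta}e^{ix\cdot\xi}e^{is\Delta}$ equals $e^{i(t+s)\Delta}$ up to a translation and a modulation. So by Plancherel's theorem,
\[
\|k*(b_-\bar b_+)\|_2\lesssim\sup_\xi\Big|\int e^{ix\cdot\xi}b_-\bar b_+\,dx\Big|
\lesssim\iint\min(N^4,|s'-s|^{-2})\|H(s)\|_1\|H(s')\|_1\,ds\,ds',
\]
where $t-N^2<s<t<s'<t+N^2$. Integration in $t$ gives a factor of at most $s'-s$. Since $\int_0^{2N^2}\tau\min(N^4,\tau^{-2})\,d\tau\lesssim\log N$, Young's inequality finishes the proof. \done

\begin{lemma}\label{ltr}
Let $H(\tau)=e^{i\tau\Delta}H_0$. The map $H_0\mapsto H(\cdot,0)$ is bounded from $\dot H^1$ to $L^2(\R)$, and
\[
\|\re H(\cdot,0)\|_{L^2(\R)}^2\le\frac1{16\pi}\|\nabla H_0\|_2^2 .
\]
For each $\nu>0$ there are $\tau_*>1$ and a radial Schwartz function $H_0$, vanishing near the origin, with $\|\nabla H_0\|_2^2=2$ and $\re H(\tau,0)\le-(1-\nu)/\sqrt{8\pi}$ on $[\tau_*-1,\tau_*]$.
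\end{lemma}

\pf Only the radial part of $H_0$ contributes. For radial data, with the unitary Fourier transform,
\[
H(\tau,0)=\frac14\int_0^\infty e^{-i\sigma\tau}\hat H_0(\sqrt\sigma)\,\sigma\,d\sigma,\qquad
\|\nabla H_0\|_2^2=\pi^2\int_0^\infty|\hat H_0(\sqrt\sigma)|^2\sigma^2\,d\sigma .
\]
Thus $\|H(\cdot,0)\|_2^2=\|\nabla H_0\|_2^2/(8\pi)$. The spectrum lies in a half line, so the real part carries exactly half of this.

Next choose a real $f$ with $\hat f\in C_c^\infty(\R\setminus0)$, $\|f\|_2^2=1/(8\pi)$, and $f\le-(1-\nu/2)/\sqrt{8\pi}$ on $[0,1]$. Then $f=\re H(\cdot,0)$ for a radial Schwartz solution with $\|\nabla H\|_2^2=2$. Multiply $H(1-\tau_*)$ by a smooth radial function that vanishes near $0$ and equals one on $|x|\ge1$. As $\tau_*\to\infty$ the change tends to zero in $H^3\subset L^\infty$. Renormalize and shift time. \done

The last lemma is Young's estimate for Stieltjes integrals \cite{Y}, with a borderline modulus of continuity. Put
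\[
\omega(t)=\frac{\min(t,\sqrt t)}{\log(2+t)},\qquad[f]=\sup_{t\ne t'}\frac{|f(t)-f(t')|}{\omega(|t-t'|)} .
\]

\begin{lemma}\label{lY}
If $f,y\in C^1[t_1,t_2]$, then $\big|\int_{t_1}^{t_2}(f-f(t_1))y'\,dt\big|\lesssim[f][y](t_2-t_1)$.
\end{lemma}

\pf The left Riemann sums for $\int f\,dy$ with $2^{j-1}$ and $2^j$ equal steps differ by at most $2^j[f][y]\,\omega(2^{-j}(t_2-t_1))^2$. The sum of $\omega(t)^2/t$ over any geometric sequence of ratio two is $O(1)$. \done

\section{Interaction Morawetz estimate}

In this section and the next, $u$ is as in theorem \ref{t1}. Testing $(\ref{beta})$ with $\phi=u$ gives $\|u\|_4^4\le\|\nabla u\|_2^2$, so $\|\nabla u\|_2\le A:=2+2\sqrt{E(u)}$. Set
\[
\gamma=\delta/4,\qquad w=P_{\le1}u,\qquad v=u-w,\qquad\rho=|v|^2,\qquad a(x)=|x|^{-\gamma}e^{-|x|^2},
\]
\[
m(t)=\|k*\rho\|_2,\qquad Z(t)=\iint\frac{a(x-y)}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy .
\]
We use the interaction identity of \cite{CKSTT} in the form given in \cite{PV}. Removing the local momentum by a Galilean transformation is an idea from \cite{D}. Nearly quadratic convex weights are used for the focusing problem in \cite{SZ}.

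\begin{lemma}\label{lMor}
For compact $J\subset I$, $\ \gamma\int_JZ\,dt\lesssim A^4\big(\|v\|_{L^\infty L^2}^2+\int_Jm\,dt\big)$.
\end{lemma}

\pf We have $(i\partial_t+\Delta)v=F(v)+e$, where $e=F(u)-F(v)-P_{\le1}F(u)$. Since $\|w\|_\infty\lesssim A$, Bernstein's inequality gives $\|e\|_2\lesssim A^3$. Kernels below are evaluated at $x-y$. Let $b(x)=xa(x)$, $j=\im(\bar v\nabla v)$, and
\[
M(t)=\iint\rho(y)\,b\cdot j(x),\qquad\Phi=(\nabla_x+\nabla_y)(v(x)\bar v(y)),\qquad T=\iint a|\Phi|^2 .
\]
Then $|M|\lesssim A^2\|v\|_2^2$. The local mass and momentum identities give
\begin{equation}\label{Mid}
\begin{aligned}
M'={}&\iint\partial_lb_p\re(\bar\Phi_p\Phi_l)-\frac12\iint(\dv b)\rho(x)^2\rho(y)\\
&+\iint\Big(2\im(\bar ve)(y)\,b\cdot j(x)+\rho(y)\re\big(2\bar e\,b\cdot\nabla v+(\dv b)\bar ve\big)(x)\Big).
\end{aligned}
\end{equation}
As usual, this is justified by mollifying $b$ and $v$; Hardy's inequality controls the singularity of $\nabla b$.

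The mass of $v$ in any unit cube $Q$ is $O(m)$. Hence $\|K*\rho\|_\infty\lesssim m$ when $|K|\lesssim e^{-|x|^2/2}$. When $|K|\lesssim|x|^{-1/2}e^{-|x|^2/2}$ we still have $\|K*\rho\|_{L^4(Q)}\lesssim m$, and so
\begin{equation}\label{cube}
\int(|K|*\rho)|v||f|\lesssim m\sum_Q\|v\|_{L^4(Q)}\|f\|_{L^2(Q)}\lesssim Am\|f\|_2 .
\end{equation}
With Cauchy--Schwarz, these bounds show that the second line of $(\ref{Mid})$ is $O(A^4m)$. As a matrix $\nabla b\ge(1-\gamma-2|x|^2)a$, and $\dv b\le4a$. Using also $(\ref{cube})$ with $f=(\rho-|u|^2)v$, we obtain
\begin{equation}\label{M1}
M'\ge(1-\gamma)T-2\iint a|u(x)|^2\rho(x)\rho(y)-CA^4m .
\end{equation}

Apply $\beta(u)\le1-\delta$ to $e^{ix\cdot\xi}f$ and minimize over $\xi$. This gives, for $f\in H^1$,
\[
2\|f\|_2^2\int|u|^2|f|^2\le(1-\delta)\iint|(\nabla_x+\nabla_y)(f(x)\bar f(y))|^2 .
\]
Take $f=e^{-\kappa|x-s|^2}v$ and integrate over $s\in\R^4$. The cross term is odd in $s-\frac{x+y}2$, and what remains is
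\[
2\iint e^{-\kappa|x-y|^2}|u(x)|^2\rho(x)\rho(y)\le(1-\delta)\iint e^{-\kappa|x-y|^2}\big(|\Phi|^2+8\kappa\rho(x)\rho(y)\big).
\]
Integrate against $\Gamma(\gamma/2)^{-1}(\kappa-1)^{\gamma/2-1}d\kappa$ on $(1,\infty)$. This turns $e^{-\kappa|x|^2}$ into $a$, and $\kappa e^{-\kappa|x|^2}$ into $(1+\frac\gamma2|x|^{-2})a$. Therefore
\begin{equation}\label{M2}
2\iint a|u(x)|^2\rho(x)\rho(y)\le(1-\delta)(T+4\gamma Z)+CA^2m .
\end{equation}

Finally, $|\Phi|^2=|(\nabla_x-\nabla_y)(v(x)v(y))|^2+\nabla\rho(x)\cdot\nabla\rho(y)$, and $\hat a\ge0$. Expanding $\int a|\nabla g+x|x|^{-2}g|^2\ge0$ gives
\[
\int a|\nabla g|^2\ge\int(1-\gamma-2|x|^2)\,a\,|x|^{-2}|g|^2 .
\]
Used in the variable $x-y$, this shows that $T\ge2Z-CA^2m$. Together with $(\ref{M1})$ and $(\ref{M2})$, it yields $M'\ge(\delta-3\gamma)T-CA^4m\ge2\gamma Z-C'A^4m$. \done

\section{Long time Strichartz estimate}

Let $\eta=(\gamma/A)^{C_0}$, with $C_0$ a large absolute constant. Let $L$ be the least dyadic number above $\eta^{-4/\gamma}$, and let $\sigma=\gamma/60$. Define
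\begin{equation}\label{env}
c_N(t)^2=\int\min\Big(\frac{|\xi|^{2\sigma}}{N^{2\sigma}},\frac{N^2}{|\xi|^2}\Big)|\xi|^2|\hat u(t,\xi)|^2\,d\xi,\qquad\text{so that}\quad\sum_Nc_N(t)^2\lesssim\frac{A^2}\gamma .
\end{equation}

\begin{theorem}\label{tLT}
Let $J\subset I$ be compact, and suppose $\|u_N\|_{L^6(J\times\R^4)}\le\eta$ for all $N<L$. Then $\|u_L\|_{L^6(J\times\R^4)}\lesssim L^2c_1(t_1)$ for every $t_1\in J$.
\end{theorem}

\pf With all norms taken over $J$, let $\fm^2=\int_Jm\,dt$ and
\[
X^2=\sum_{N\le1}N^2\|u_N\|^2_{L^\infty L^2\cap L^2L^4},\qquad Y=\sum_{N\ge2}N^{\gamma/12}\|u_N\|_{L^6L^3},
\]
\[
\Theta=\|v\|_{L^\infty L^2}+\||\nabla|^{1+\sigma}w\|_{L^\infty L^2\cap L^2L^4}.
\]
The quantities $\fm$, $X$ and $\Theta$ are finite by the local theory.\medskip

\noindent\emph{Step 1: the bound for $Y$.} For $N\ge2$ we have $|u_N|^2\lesssim(N^4\la Nx\ra^{-10})*\rho$. Dominate this kernel by a sum of indicators of cubes of diameter $1/N$. Then
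\begin{equation}\label{L4}
\|u_N\|_4^4\lesssim N^4\iint_{|x-y|\le1/N}\rho(x)\rho(y)\lesssim\min(N^{2-\gamma}Z,\,N^4m^2).
\end{equation}
In particular $\|u_N\|_{L^2L^4}\lesssim N\fm$. For $N\ge L$, lemma \ref{lMor} gives
\[
\|u_N\|_{L^6L^3}^6\le\int_J\|u_N\|_4^4\|u_N\|_2^2\,dt\lesssim\gamma^{-1}A^6N^{-\gamma}(\Theta+\fm)^2 .
\]
For $2\le N<L$, interpolation with the $L^6_{t,x}$ norm gives
\[
\|u_N\|_{L^6L^3}^6\le\eta^2\|u_N\|_{L^2L^4}^{4/3}\|u_N\|_{L^\infty L^2}^{8/3}\lesssim\eta^2A^2N^{-2/3}(\Theta+\fm)^2 .
\]
Summing over $N$,
\begin{equation}\label{Y}
Y^3\lesssim\gamma^{-4}A^3(\eta+L^{-\gamma/4})(\Theta+\fm)\lesssim\eta^{1/2}(\Theta+\fm).
\end{equation}

\noindent\emph{Step 2: low frequencies.} By the Littlewood--Paley theorem,
\begin{equation}\label{ref}
\|w\|_{L^6L^6}^6\lesssim\eta^4\sum_{N_1\le N_2\le N_3\le1}\|u_{N_1}\|_{L^6L^{12}}\|u_{N_3}\|_{L^6L^4}\lesssim\eta^4X^2,
\end{equation}
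since Bernstein's inequality from $L^6L^{12/5}$ gains $(N_1/N_3)^{1/3}$. Hence
\[
\|w\|_{L^4L^8}^2\le\|w\|_{L^6L^6}\|w\|_{L^3L^{12}}\lesssim\eta^{2/3}A^{1/3}X .
\]
Now $|F(u)-F(w)|\lesssim|w|^2|v|+|v|^3$. So $(\ref{str})$ and Bernstein's inequality give $X\lesssim A+A\|w\|^2_{L^4L^8}+Y^3$, and therefore $X\lesssim A+Y^3$.

Assume for now that $Y\le1$. Then $\Theta\lesssim A$ and $\|w\|^2_{L^4L^8}+\|w\|^2_{L^6L^6}\lesssim\eta^{1/2}$. Bernstein's inequality bounds $\|w\|_{L^6L^{12}}$ both by $\|w\|_{L^6L^6}$ and by $\Theta$. By the fractional product rule and H\"older's inequality,
\begin{equation}\label{force}
\||\nabla|^{1+\sigma}F(w)\|_{L^2L^{4/3}}+\|w^2v\|_{L^2L^{4/3}}+\|wv^2\|_{L^2L^{4/3}}\lesssim\eta^{1/2}\Theta+Y^3 .
\end{equation}

\noindent\emph{Step 3: the bound for $\fm$.} We have $\|v(\cdot-y)-v\|_{L^6L^3}\lesssim|y|^{\gamma/12}Y$. The kernel of $P_N$ has mean zero, so $\|P_NF(v)\|_{L^2L^1}\lesssim N^{-\gamma/12}Y^3$. By the support of $\hat k$, $k*\rho\lesssim\sum_{N\ge2}k*|u_N|^2$. Apply lemma \ref{lDD} to $u_N$ with $H=P_NF(v)$, and sum using $(\ref{force})$. This gives $\fm\lesssim\Theta+\gamma^{-1}Y^3$. With $(\ref{Y})$, we conclude that
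\begin{equation}\label{mY}
\fm\lesssim\Theta,\qquad Y^3\lesssim\eta^{1/2}\Theta .
\end{equation}
In particular $Y\le\frac12$. The same argument applies on subintervals of $J$, so continuity in the right endpoint removes the assumption $Y\le1$.\medskip

\noindent\emph{Step 4: almost conservation of mass.} We have $\frac d{dt}\|v\|_2^2=2\im\int\bar ve$, where
\[
e=[F(u)-F(v)-F(w)]+P_{>1}F(w)-P_{\le1}[F(u)-F(w)].
\]
The last two terms are $O(\eta^{1/2}\Theta)$ in $L^2L^{4/3}$. They pair only with $P_{\le8}v$, which is $O(\Theta)$ in $L^2L^4$. The first term contributes $O(\iint|w|^2|v|^2+|w||v|^3)$. Here
\[
\iint|w|^2|v|^2=\iint|w|^2P_{\le4}\rho\lesssim\int_J\|w\|_8^2\|v\|_2\,m^{1/2}\,dt\lesssim\eta^{1/2}\Theta^2 .
\]
Let $1/p=1/2-\sigma$. Bernstein's inequality gives $\|w\|_{L^pL^\infty}\lesssim\sum_{N\le2}N^\sigma\Theta\lesssim\gamma^{-1}\Theta$. For $N\ge2$ we have $\|u_N\|^3_{L^3L^3}\le\|u_N\|^2_{L^2L^4}\|u_N\|_{L^\infty L^2}\lesssim A^2N\Theta$. Interpolating with $(\ref{mY})$,
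\[
\|u_N\|^3_{L^{3p'}L^3}\lesssim(N^{-\gamma/4}\eta^{1/2}\Theta)^{1-2\sigma}(A^2N\Theta)^{2\sigma}\lesssim AN^{-\gamma/8}\eta^{1/4}\Theta .
\]
Thus $\iint|w||v|^3\lesssim\gamma^{-4}A\eta^{1/4}\Theta^2\lesssim\eta^{1/8}\Theta^2$.

We bound the other part of $\Theta$ by the Strichartz estimate from $t_1$, using $(\ref{force})$ and $(\ref{mY})$. Altogether $\Theta^2\lesssim c_1(t_1)^2+\eta^{1/8}\Theta^2$, so $\Theta\lesssim c_1(t_1)$. Finally,
\[
\|u_L\|_{L^6L^6}\lesssim L\|u_L\|_{L^2L^4}^{1/3}\|u_L\|_{L^\infty L^2}^{2/3}\lesssim L^2\Theta .\qquad\Box
\]

The next argument counts the scales at which energy is present, in the spirit of \cite{B,Tao,CKSTT}.\medskip

\noindent\emph{Proof of theorem \ref{t1}:} We may take $I$ compact. Call $J\subset I$ terminal if $\|u_N\|_{L^6(J\times\R^4)}\le\eta$ for all $N$. Step 2, with $w=u$ and $v=0$, shows that $S_J(u)\lesssim\eta^4A^2\le1$ for such $J$.

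If $J$ is not terminal, there is a least $N=N(J)$ for which this inequality fails, because $u\in L^6_{t,x}$. After rescaling, theorem \ref{tLT} says that
\[
\eta<\|u_N\|_{L^6(J\times\R^4)}\lesssim L^2c_{N/L}(t)\le L^2A\qquad\text{for all }t\in J .
\]
Cut $J$ into $O((L^2A/\eta)^6)$ intervals on which $\|u_N\|_{L^6_{t,x}}\le\eta$. Each of them is terminal or has a strictly larger $N(\cdot)$. Start from $I$ and repeat. The intervals in a nested chain have a common point $t$, so by $(\ref{env})$ the chain has length $O(\gamma^{-1}A^2L^4\eta^{-2})$. Hence $S_I(u)\le\exp(L^{10})$, which is the stated bound.

For the last assertion, note that a solution that scatters has $\|u(t)\|_4\to0$. \done

\section{Concentration compactness}

From now on $\|\cdot\|$ is the $\dot H^1$ norm and $\la f,g\ra=\re\int f\bar g$. For $z\in\mathbf C\setminus0$ and $X\in\R^4$, put
\[
Gf=\frac z{|z|^2}f\Big(\frac{x-X}{|z|}\Big),\qquad q=\frac1{|z|^2+|x-X|^2/8},\qquad W_{z,X}=GW=zq .
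\]
Let $\mathcal W$ be the set of all $W_{z,X}$. This parametrization makes the tail $8z/|x-X|^2$ linear in $z$. The next lemma follows the scheme of \cite{KM,DM2}.

\begin{lemma}\label{lcc}
Suppose $\sup_{I_n}\|u_n(t)\|\le\|W\|$. If $S_{I_n}(u_n)\to\infty$, then $E(u_n)\to E(W)$. If the scattering sizes on both components of $I_n\setminus\{t_n\}$ tend to infinity, then $\mathrm{dist}(u_n(t_n),\mathcal W)\to0$.
\end{lemma}

\pf By theorem \ref{t1} and $(\ref{beta})$, there are times at which $\|u_n\|_4\to\|W\|_4$ and $\|u_n\|\to\|W\|$. This proves the first claim.

Apply the profile decomposition \cite{Ker,KVnotes} to a subsequence of $u_n(t_n)$. We use two of its properties. The energy and the kinetic energy decouple. Also, if every nonlinear profile scatters in both directions, then the maximal extensions of the $u_n$ have bounded scattering size.

If $\|f\|\le\|W\|$, then $E(f)\ge\frac14\|f\|^2$. So unless there is just one profile and the remainder tends to zero in $\dot H^1$, theorem \ref{tD} applies to every nonlinear profile, which is a contradiction. The time parameter of the single profile is bounded, since otherwise small data theory would bound the scattering size on one side of $t_n$.

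Thus $u_n(t_n)\to\phi$ modulo symmetries, with $E(\phi)=E(W)$ and $\|\phi\|\le\|W\|$. By stability, the solution with data $\phi$ scatters in neither direction. Theorem \ref{tM} forces $\|\phi\|=\|W\|$. Then $\|\phi\|_4=\|W\|_4$, so $\phi\in\mathcal W$. \done

\section{Soliton}

\subsection{The linearized flow}

Equation $(\ref{nls})$ reads $iu_t=E'(u)$. Let $\cL=E''(W_{z,X})$. At $(z,X)=(1,0)$,
\[
\cL(f_1+if_2)=L_+f_1+iL_-f_2,\qquad L_+=-\Delta-3W^2,\quad L_-=-\Delta-W^2 .
\]
On $\dot H^1$, $L_-$ is nonnegative and $L_+$ has one negative direction. The kernel of $\cL$ is spanned by $\nabla W_{z,X}$ and the functions
\[
K[b]=D_zW_{z,X}[b]=bq-2z\re(\bar zb)q^2,\qquad b\in\mathbf C ;
\]
see \cite{BE}. For the rest of this subsection $(z,X)=(1,0)$. By \cite{DM1}, there are $e_0>0$ and nonzero radial Schwartz functions $Y_+$ and $Y_-=\bar Y_+$ with $-i\cL Y_\pm=\pm e_0Y_\pm$.

Let $\alpha_\pm(f)=\la if,Y_\mp\ra$. These functionals vanish on $\ker\cL$. If $Y_+=Y_1+iY_2$, then
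\[
-\la L_+Y_1,Y_1\ra=e_0\la Y_1,Y_2\ra=\la L_-Y_2,Y_2\ra>0 .
\]
So $\alpha_+(Y_+)\ne0$, and $Y_1$ is a negative direction. If $\alpha_\pm(f)=0$, then $\la\cL f,Y_1\ra=0$. Hence $\la\cL f,f\ra\ge0$, with equality only on the kernel.

Fix $\phi_1,\dots,\phi_6\in C_c^\infty$, two radial and four odd, dual to the basis $K[1],K[i],\nabla W$. The form $\la\cL f,f\ra$ is a compact perturbation of $\|f\|^2$, so
\begin{equation}\label{coer}
\|f\|^2\lesssim\la\cL f,f\ra+C\Big(\alpha_+(f)^2+\alpha_-(f)^2+\sum_j\la f,\phi_j\ra^2\Big).
\end{equation}
The flow of $if_t=\cL f$ on $\dot H^1$ preserves this form. It therefore induces an orthogonal group on $\mathcal H=\{\alpha_\pm=0\}/\ker\cL$, with norm $\la\cL f,f\ra^{1/2}$.

\begin{lemma}\label{lspec}
The complexification of this group has no eigenvectors.
\end{lemma}

\pf An invariant vector gives $f\in\dot H^1$ with $i\cL f\in\ker\cL\cap\dot H^{-1}$. Consider even and odd parts. If $b\ne0$, then $K[b]\notin L^2$, so $K[b]\notin\dot H^{-1}$. If one directional derivative of $W$ were in $\dot H^{-1}$, then all would be, and $W$ would be in $L^2$. Hence $\cL f=0$.

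For a nonzero eigenvalue, we adjust by kernel elements and take real and imaginary parts. It remains to show that real $f,g\in\dot H^1$ with
\[
L_-g=\lambda f,\qquad L_+f=\lambda g,\qquad\lambda>0,
\]
must vanish. Such $f,g$ are smooth and lie in $\dot H^1\cap\dot H^{-1}\subset L^2$. Project onto a normalized spherical harmonic of degree $n$. The functions $r^{3/2}(f\pm g)$ solve $y''\pm\lambda y=0$, up to linear terms with $O(r^{-2})$ coefficients. By Levinson's theorem \cite[Chapter 3]{CL}, this system has a basis of solutions asymptotic to $e^{\pm i\sqrt\lambda r}$ and $e^{\pm\sqrt\lambda r}$. So $f$, $g$ and their derivatives decay exponentially.

Pair the two equations first with $f$ and $g$, and then with $x\cdot\nabla f+2f$ and $x\cdot\nabla g+2g$. Eliminating $\la\nabla f,\nabla g\ra$ and multiplying by $\lambda$ gives
\begin{equation}\label{poh}
\|L_-g\|_2^2+\lambda^2\|g\|_2^2=2\int(L_-g)\,W\,x\cdot(W\nabla g-g\nabla W)\,dx=:\mathcal R .
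\end{equation}
Put $r=\sqrt8e^t$, $S=\sech^2t$, $T=\tanh t$, $\kappa=n(n+2)$ and $p=g'+(1+T)g$. Then
\[
r^2L_-g=-g''-2g'+(\kappa-2S)g=-p'-(1-T)p+\kappa g,
\]
and integration by parts gives $\mathcal R=4\int S(\kappa(1+2T)g^2-p^2)\,dt$. If $n=0$, then $\mathcal R\le0$. If $n\ge1$, further integrations by parts give
\begin{align*}
\|L_-g\|_2^2-\mathcal R={}&\int\big(g''^2+10g'^2+(9-24S^2)g^2\big)\,dt\\
&+(\kappa-3)\int\big(2g'^2+(\kappa+3-8S(1+T))g^2\big)\,dt .
\end{align*}
The second line is nonnegative, because $\kappa=3$ or $\kappa\ge8$, while $8S(1+T)\le256/27<11$.

For the first line, let $P=(1-\partial_t^2)(9-\partial_t^2)$. The kernel of $P^{-1}$ is positive, and $P\sech t=24\sech^5t$. So $24SP^{-1}S$ fixes the positive function $\sech^3t$. By Schur's test its norm on $L^2$ is at most one, that is, $P\ge24S^2$.

In all cases $\mathcal R\le\|L_-g\|_2^2$. Then $(\ref{poh})$ gives $g=0$, and hence $f=0$. \done

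\subsection{Modulation}

While $u(t)$ is close to $\mathcal W$, the implicit function theorem gives $C^1$ parameters $z=|z|e^{i\theta}$ and $X$ such that
\[
u=W_{z,X}+h,\qquad\la G^{-1}h,\phi_j\ra=0,\qquad\|h\|\lesssim\mathrm{dist}(u,\mathcal W).
\]
If $u$ is radial, then $X=0$. The remainder solves
\begin{equation}\label{heq}
ih_t+iK[z']-iX'\cdot\nabla W_{z,X}=\cL h-\cN,\qquad|\cN|\lesssim|W_{z,X}||h|^2+|h|^3,
\end{equation}
and
\begin{equation}\label{en}
E(u)-E(W)=\tfrac12\la\cL h,h\ra+O(\|h\|^3).
\end{equation}
Write $\alpha_\pm(t)=\alpha_\pm(G^{-1}h)$ and $ds=|z|^{-2}dt$. Pairing $(\ref{heq})$ with $GY_\mp$ gives
\begin{equation}\label{al}
|\partial_s\alpha_\pm\mp e_0\alpha_\pm|\lesssim\|h\|^2 .
\end{equation}

Suppose now that $\frac12\le|z|\le2$, and write $\|h\|_{loc}=\|W_{z,X}h\|_2$. Differentiating the orthogonality conditions gives
\begin{equation}\label{par}
|z'|+|X'|\lesssim\|h\|_{loc}+\|h\|^2 .
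\end{equation}
We test $(\ref{heq})$ against two more functions. Both are even about $X$, so the term $X'\cdot\nabla W_{z,X}$ drops out.

The first is $\Gamma=2zq^2\in L^{4/3}$. Since $L_+(W^2)=-W^3$ and $\int W^3=32\pi^2$,
\[
\cL\Gamma=-2|z|^{-2}|W_{z,X}|^2W_{z,X},\qquad\la iK[z'],\Gamma\ra=-64\pi^2\theta' .
\]
Using $\|u\|^2=2E(u)+\frac12\|u\|_4^4$ and $(\ref{par})$, we obtain the virial identity
\begin{equation}\label{vir}
\frac{\|u\|^2-\|W\|^2-2(E(u)-E(W))}{|z|^2}=64\pi^2\theta'-\frac d{dt}\la ih,\Gamma\ra+O(\|h\|\|h\|_{loc}+\|h\|^3).
\end{equation}

The second is $\chi_\rho K[b]$, where $|b|\le1$, $\rho\ge1$ and $\chi_\rho=\chi((x-X)/\rho)$. Here $\chi$ is a smooth radial cutoff, equal to one on $|x|\le1$ and supported in $|x|\le2$. Truncating a zero resonance at the parabolic radius is a familiar device; see for example \cite{MRR}. We have
\begin{equation}\label{mrho}
\la iK[\zeta],\chi_\rho K[b]\ra=m_\rho\re(i\zeta\bar b),\qquad m_\rho=\int\chi_\rho q(q-2|z|^2q^2)=128\pi^2\log\rho+O(1),
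\end{equation}
and $m_\rho$ is a Lipschitz function of $|z|$, uniformly in $\rho$. Moreover,
\begin{equation}\label{sizes}
\|\chi_\rho K[b]\|_{4/3}\lesssim\rho,\qquad\|\cL(\chi_\rho K[b])\|_{4/3}\lesssim\rho^{-1},\qquad\|\chi_\rho K[b]\|_2^2\lesssim\log2\rho .
\end{equation}
The $z$ derivatives of $K[b]$ are $O(\la x-X\ra^{-4})$. In the $X$ derivative of the test function we move the gradient onto $h$. This gives
\begin{equation}\label{zeq}
m_\rho\re(iz'\bar b)+\frac d{dt}\la ih,\chi_\rho K[b]\ra=\la h,\cL(\chi_\rho K[b])\ra+O\big(\|h\|^2\sqrt{\log2\rho}\big).
\end{equation}

\subsection{The parabolic limit}

Consider a sequence of solutions, with the index suppressed. Fix $\tau_*\ge1$. Let $\ep>0$, $R\to\infty$ and $\ell=\log R$, and assume
\begin{equation}\label{hyp}
\ep R^2\ell^2\lesssim1,\qquad z(0)\to1,\qquad\|h(t)\|^2\lesssim\ep\quad\text{on }[0,\tau_*R^2].
\end{equation}

\begin{lemma}\label{losc}
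We have $[z]\lesssim\sqrt\ep$. In particular $|z-z(0)|\lesssim\sqrt\ep R/\ell\to0$. The same holds on any shorter interval $[0,t_*]$ on which $(\ref{hyp})$ is assumed.
\end{lemma}

\pf Let $B=[z]/\sqrt\ep$, computed on an interval $[0,t_*]$ on which $\frac12\le|z|\le2$. Increments over bounded times are controlled by $(\ref{par})$. For large $\rho$, integrate $(\ref{zeq})$ over an interval $[t_1,t_2]$ of length $\rho^2$, and use lemma \ref{lY} to freeze $m_\rho$. By $(\ref{sizes})$,
\[
(\log\rho)\,|z(t_2)-z(t_1)|\lesssim\sqrt\ep\rho+\ep\rho^2(\sqrt\ell+B^2).
\]
So $B\lesssim1+\sqrt\ep R(\sqrt\ell+B^2)\lesssim1+B^2/\ell$. Continuity in $t_*$ completes the proof. \done

\begin{lemma}\label{lloc}
If in addition $\sup_t|\alpha_\pm(t)|=o(\sqrt\ep)$, then
\begin{equation}\label{loc}
\int_0^{\tau_*R^2}\|h\|_{loc}^2\,dt=o(\ep R^2).
\end{equation}
\end{lemma}

\pf Fix $T_0$, and take any sequence of subintervals of length $T_0$. Translate them to $[0,T_0]$ and recenter $h$ at $X(t)$. The map $f\mapsto Wf$ is compact from $\dot H^1$ to $L^2$. So by $(\ref{heq})$ and $(\ref{par})$, a subsequence of $h/\sqrt\ep$ converges weakly in $\dot H^1$ and uniformly in $\|\cdot\|_{loc}$.

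The limit $f$ satisfies $\alpha_\pm(f)=\la f,\phi_j\ra=0$ and $f_t+i\cL f\in\ker\cL$. It thus represents a bounded orbit in $\mathcal H$. By lemma \ref{lspec} and the RAGE theorem \cite[Theorem XI.115]{RS}, $T_0^{-1}\int_0^{T_0}\|Wf\|_2^2\,dt\to0$ as $T_0\to\infty$, uniformly over such orbits. Now cover $[0,\tau_*R^2]$ by intervals of length $T_0$. \done

\begin{theorem}\label{tlim}
Assume $(\ref{hyp})$ and $(\ref{loc})$, and set
\[
H_R(\tau,y)=\frac R{\sqrt\ep}h(R^2\tau,X(R^2\tau)+Ry),\qquad Z_R(\tau)=\frac\ell{\sqrt\ep R}\big(z(R^2\tau)-z(0)\big).
\]
Along a subsequence, $H_R(\tau)\rightharpoonup H(\tau)=e^{i\tau\Delta}H(0)$ in $\dot H^1$ for all $\tau\in[0,\tau_*]$, and
\[
Z_R(\tau)\to\frac i4\int_0^\tau H(\tau',0)\,d\tau' .
\]
\end{theorem}

\pf The functions $H_R$ are bounded in $\dot H^1$. Rescale $(\ref{heq})$, pair it with a function in $C_c^\infty(\R^4\setminus0)$, and integrate in $\tau$. Every term other than $(i\partial_\tau+\Delta)H_R$ tends to zero uniformly:
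\begin{itemize}
\item the potential and nonlinear terms are $O(R^{-2}+\sqrt\ep)$;
\item the term $RX'\cdot\nabla H_R$ from the moving center is $O(R\sqrt\ep)$;
\item the term with $X'\cdot\nabla W_{z,X}$ is $O(\ep^{-1/2}\int|X'|\,d\tau)$, which is $o(1)$ by $(\ref{par})$ and $(\ref{loc})$;
\item $K[z']=8z'R^{-2}|y|^{-2}+O(|z'|R^{-4})$ contributes $O(1/\ell)$, by lemma \ref{losc}.
\end{itemize}
By the Arzel\`a--Ascoli argument, a subsequence converges weakly for every $\tau$. The limit solves the free equation away from $y=0$. It solves it everywhere, since $C_c^\infty(\R^4\setminus0)$ is dense in $H^1$.

Let $\psi=8\chi(y)/|y|^2$. Then $\Delta\psi=\psi_1-32\pi^2\delta_0$, with $\psi_1$ smooth and supported in $1\le|y|\le2$. Integrate $(\ref{zeq})$ with $\rho=R$, freeze $m_R$ by lemma \ref{lY}, and divide by $\sqrt\ep R$. The result is
\[
128\pi^2iZ_R(\tau)+\Big[i\int H_R\psi\,dy\Big]_0^\tau=-\int_0^\tau\!\!\int H_R\psi_1\,dy\,d\tau'+o(1).
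\]
On the other hand, by density and lemma \ref{ltr}, the free solution satisfies
\[
\Big[i\int H\psi\,dy\Big]_0^\tau=-\int_0^\tau\!\!\int H\psi_1\,dy\,d\tau'+32\pi^2\int_0^\tau H(\tau',0)\,d\tau' .
\]
Subtract the two identities. \done

\section{The upper bound}

Take $\delta\to0$ and solutions on compact intervals with $\|u(t)\|^2\le\|W\|^2-\delta$. We may assume that their scattering sizes tend to infinity. By lemma \ref{lcc}, $\ep:=E(u)-E(W)\to0$.

Fix a small $\eta_0>0$. By the same lemma, after we remove two end intervals of bounded scattering size, $\|h\|\le\eta_0$ on what is left. There, by stability, an interval of unit length in $s$ has scattering size $O(1)$. This improves to $\int W^6+o(1)$ if $\|h\|=o(1)$.

Let $r=|\alpha_+|+|\alpha_-|$. By $(\ref{coer})$ and $(\ref{en})$, $\|h\|^2\lesssim\ep+Cr^2$. Integrate $(\ref{al})$ from the right end for $\alpha_+$ and from the left end for $\alpha_-$. With $d(s)$ the distance to the ends and $\ep_+=\max(\ep,0)$,
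\[
r(s)\lesssim e^{-e_0d(s)}+\ep_++\eta_0\int e^{-e_0|s-s'|}r(s')\,ds' .
\]
For small $\eta_0$ this implies $r(s)\lesssim\ep_++e^{-e_0d(s)/2}$. Remove two more end intervals, of $s$-length $C|\log\delta|$. On the remaining interval $J$ we have $r\lesssim\ep_++\delta^4$.

If $J$ is empty, the scattering size is $O(|\log\delta|)$. Otherwise $\delta\lesssim\|h\|$ forces $\ep\gtrsim\delta^2$. Hence
\[
\|h\|^2+|\alpha_+|+|\alpha_-|\lesssim\ep\quad\text{on }J .
\]
Use the symmetries to arrange that $J=[0,T]$ and $z(0)=1$.

Fix $c>4\pi^3$. Let $\delta'=\max(\delta,\ep/2)$, and define $R>1$ by $R^2\ell^2=c/\delta'$. We claim that eventually $T<R^2$.

If not, then along a subsequence $(\ref{hyp})$ and $(\ref{loc})$ hold with $\tau_*=1$. By $(\ref{en})$ and $(\ref{loc})$, the limit in theorem \ref{tlim} has $\|H\|^2\le2$. So by lemma \ref{ltr},
\[
|\theta(R^2)-\theta(0)|\le\Big(\frac14\Big|\int_0^1\re H(\tau,0)\,d\tau\Big|+o(1)\Big)\frac{\sqrt\ep R}\ell\le\frac{1+o(1)}{4\sqrt{8\pi}}\cdot\frac{\sqrt\ep R}\ell .
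\]
Integrate $(\ref{vir})$ over $[0,R^2]$. The errors are $O(\sqrt\ep)+o(\ep R^2)$, so
\[
(\delta+2\ep)R^2\le(1+o(1))\sqrt{32\pi^3}\,\frac{\sqrt\ep R}\ell .
\]
Since $(\delta+2\ep)^2\ge8\delta'\ep$, this gives $\delta'R^2\ell^2\le4\pi^3+o(1)$. That contradicts the choice of $c$, and proves the claim.

Thus $T<R^2\le(4c+o(1))\delta^{-1}(\log\delta)^{-2}$. By lemma \ref{losc}, $|z|=1+o(1)$ on $J$. The total scattering size is therefore at most $(\int W^6+o(1))T+O(|\log\delta|)$. Letting $c\downarrow4\pi^3$,
\[
\limsup_{\delta\to0}\delta(\log\delta)^2\mathcal S(\delta)\le16\pi^3\cdot\frac{16\pi^2}5=\frac{256\pi^5}5 .
\]

\section{The lower bound}

Fix a small $\nu>0$, and take $H_0$ and $\tau_*$ from lemma \ref{ltr}. For $R\to\infty$ put
\[
\ep=\frac{2\pi^3}{R^2\ell^2},\qquad\mu=\frac{\sqrt\ep}{R^2},\qquad\text{so that}\quad\ep^{3/2}\sim\frac\mu{\ell^2},\quad\frac{\mu R}\ell\sim\ep .
\]
Consider the smooth radial solutions with data
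\[
u(0)=W+h_0+aY_+,\qquad h_0=\frac{\sqrt\ep}RH_0\Big(\frac xR\Big),\qquad a\in[-C_1\mu,C_1\mu].
\]
We need the kinetic energy bound at every time, and not just on average. For this we estimate $v=u_t$, which solves $iv_t=E''(u)v$. Write
\[
v=K[\zeta]+g,\qquad\zeta=z',\qquad g=h_t,\qquad\tilde\alpha_\pm=\alpha_\pm(G^{-1}v)=\alpha_\pm(G^{-1}g).
\]
The function $E'(W+h_0)$ is supported in $|x|\gtrsim R$ and is $O(\mu)$ in $\dot H^1$. So at $t=0$,
\begin{equation}\label{init}
|z-1|+\|h-h_0\|+|\zeta|+\|g\|\lesssim\mu,\qquad\tilde\alpha_+=e_0\alpha_+(Y_+)a+o(\mu).
\end{equation}
Fix $C_1$ so that at the two extreme values of $a$, $\tilde\alpha_+(0)$ has opposite signs and modulus greater than $\mu$.

\begin{lemma}\label{lboot}
Let $B\ge1$. Suppose that $|\tilde\alpha_+|\le\mu$, $\|g\|\le B\mu$ and $|\zeta|\le B^2\ep$ on $[0,t_*]\subset[0,\tau_*R^2]$. If $R$ is large in terms of $B$, then on this interval
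\[
[\zeta]\lesssim B\mu,\qquad|\zeta|\lesssim B\ep,\qquad\|g\|\lesssim\mu,
\]
with constants independent of $B$.
\end{lemma}

\pf The symbols $O$ and $o$ may depend on $B$, but $\lesssim$ does not. The hypotheses give $\|h\|=O(\sqrt\ep)$, $z=1+o(1)$ and $\|v\|=O(\ep)$. Since $\cL h=iv+\cN$,
\begin{equation}\label{ell}
\la\cL h,\Xi\ra=O(\ep)\quad\text{whenever }|\Xi|\lesssim\la x\ra^{-4}.
\end{equation}
Let $E_3$ and $E_4$ be the third and fourth derivatives of $E$ at $W_{z,0}$. They are bounded multilinear forms on $L^4$. Let $W_j=D_z^jW_{z,0}[\zeta,\dots,\zeta]$. Thus $W_1=K[\zeta]$, and $W_j=O(\ep^j\la x\ra^{-4})$ for $j=2,3$. Differentiating $E'(W_{z,0})=0$ gives
\begin{equation}\label{ids}
\begin{aligned}
&\cL D_z^2W_{z,0}[\zeta,b]+E_3(W_1,K[b],\cdot)=0,\\
&\cL W_3+3E_3(W_1,W_2,\cdot)+E_4(W_1,W_1,W_1,\cdot)=0 .
\end{aligned}
\end{equation}
In particular $E_3(W_1,W_1,W_1)=0$. The equation for $v$ is
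\begin{equation}\label{veq}
iv_t=\cL g+E_3(h,v,\cdot)+\tfrac12E_4(h,h,v,\cdot).
\end{equation}

\noindent\emph{Step 1: the bounds for $\zeta$.} Differentiate the orthogonality conditions twice and use $(\ref{veq})$. This gives $|\zeta'|\lesssim B\mu$.

For $1\le\rho\lesssim R$, pair $(\ref{veq})$ with $\chi_\rho K[b]$. By $(\ref{ell})$ and $(\ref{ids})$, $E_3(h,W_1,K[b])=O(\ep^2)$. Also $\|(1-\chi_\rho)K[b]\|_4\lesssim\rho^{-1}$. Hence, by $(\ref{sizes})$,
\[
\Big|\frac d{dt}\la iv,\chi_\rho K[b]\ra\Big|\lesssim\frac{B\mu}\rho+O\Big(\ep^2+\sqrt\ep\mu+\frac{\ep^{3/2}}\rho\Big)\lesssim\frac{B\mu}\rho .
\]
The pairing differs from $m_\rho\re(i\zeta\bar b)$ by $\lesssim B\mu\rho$. Over a time $\rho^2$, $m_\rho$ varies by $O(\ep\rho^2)$, and $\ep^2\rho^2=o(\mu\rho)$. So for large $\rho$, $\zeta$ varies by $\lesssim B\mu\rho/\log\rho$ over such a time. This proves $[\zeta]\lesssim B\mu$, and then $|\zeta|\lesssim\mu+B\mu R/\ell\lesssim B\ep$.\medskip

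\noindent\emph{Step 2: the bound for $g$.} Let $\mathcal E=\la E''(u)v,v\ra$. By $(\ref{ids})$ and $(\ref{ell})$,
\[
\mathcal E=\la\cL g,g\ra-\la\cL h,W_2\ra+O(\ep^{3/2}\mu+\ep^3)=\la\cL g,g\ra+o(\mu^2).
\]
Since $\la iv_t,v_t\ra=0$,
\begin{align*}
\mathcal E'&=E_3(v,v,v)+E_4(h,v,v,v)\\
&=-3\la\cL g,W_2\ra+E_4(h,W_1,W_1,W_1)+O(\ep\mu^2)\\
&=-3\la iv_t,W_2\ra-\la\cL h,W_3\ra+O(\ep\mu^2).
\end{align*}
The last line uses $(\ref{veq})$ and the second identity in $(\ref{ids})$. By $(\ref{ell})$, $\la\cL h,W_3\ra=O(\ep^4)=O(\ep\mu^2)$. Integrating by parts in time and using $|\zeta'|=O(\mu)$,
\[
\mathcal E(t)-\mathcal E(0)=6\int_0^t\la iW_1,D_z^2W_{z,0}[\zeta,\zeta']\ra\,dt'+O(\ep^3+\ep\mu^2R^2).
\]
The integrand has the form $f\cdot\zeta'$, with $f$ quadratic in $\zeta$ and smooth in $z$. By step 1, $f=O(\ep^2)$ and $[f]=O(\ep\mu+\ep^3R\ell)=O(\ep\mu)$. By lemma \ref{lY}, the integral is also $O(\ep^3+\ep\mu^2R^2)$, and this is $o(\mu^2)$. Hence $\la\cL g,g\ra\lesssim\mu^2$.

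Pairing $(\ref{veq})$ with $GY_\mp$ gives
\begin{equation}\label{tal}
\tilde\alpha_\pm'=\pm e_0|z|^{-2}\tilde\alpha_\pm+O(\ep^{3/2})=\pm e_0|z|^{-2}\tilde\alpha_\pm+o(\mu),
\end{equation}
so $|\tilde\alpha_-|\lesssim\mu$. The differentiated orthogonality conditions give $\la G^{-1}g,\phi_j\ra=O(\ep^{3/2})$. Now $(\ref{coer})$ yields $\|g\|\lesssim\mu$. \done

Fix $B$ large. By $(\ref{init})$ and continuity, the solution exists and obeys the bounds of lemma \ref{lboot} as long as $t\le\tau_*R^2$ and $|\tilde\alpha_+|\le\mu$. We choose $a$ by the standard shooting argument, as in \cite{CMM}. Suppose that for every $a$ there is a first time in $[0,\tau_*R^2)$ at which $|\tilde\alpha_+|\ge\mu$. By $(\ref{tal})$ the crossing is transversal, so the sign of $\tilde\alpha_+$ at that time is locally constant in $a$. This contradicts the choice of $C_1$.

So for some $a$ the bounds hold on all of $[0,\tau_*R^2]$, and $(\ref{hyp})$ is satisfied. Since $\cL h=iv+\cN$, any weak limit of $h(t)/\sqrt\ep$ lies in $\ker\cL$. It is orthogonal to the $\phi_j$, so it is zero. Thus $\|h\|_{loc}=o(\sqrt\ep)$ uniformly in $t$, and theorem \ref{tlim} applies with $H(0)=H_0$.

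The derivatives $Z_R'=R\ell\zeta/\sqrt\ep$ are bounded. They are equicontinuous, because $[\zeta]\lesssim\mu$ and $\ell\,\omega(R^2\tau)/R\lesssim\tau^{1/4}$. Hence $Z_R'\to\frac i4H(\cdot,0)$ uniformly. On $I=[(\tau_*-1)R^2,\tau_*R^2]$ we therefore have
\[
64\pi^2\theta'=\frac{16\pi^2\sqrt\ep}{R\ell}\big(\re H(t/R^2,0)+o(1)\big)\le-4(1-\nu)\ep+o(\ep).
\]
By $(\ref{en})$, $E(u)-E(W)=\ep+o(\ep)$. Also $\frac d{dt}\la ih,\Gamma\ra=O(\mu)=o(\ep)$. So for large $R$, $(\ref{vir})$ gives
\[
\|u(t)\|^2\le\|W\|^2-(2-5\nu)\ep\qquad\text{for all }t\in I .
\]
By stability, $S_I(u)=(\int W^6+o(1))R^2$. Given a small $\delta$, choose $R$ so that $(2-5\nu)\ep=\delta$. Then $\ell=(\frac12+o(1))|\log\delta|$, and
\[
\mathcal S(\delta)\ge S_I(u)=\frac{16\pi^2}5\cdot\frac{8\pi^3(2-5\nu)+o(1)}{\delta(\log\delta)^2}.
\]
Letting $\nu\to0$ completes the proof of theorem \ref{t2}. $\Box$

\end{document}
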